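\documentclass[12pt,reqno]{amsart}
\usepackage{geometry,amssymb}

\newcommand{\Sn}{{\mathbb S^n}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\cV}{{\mathcal V}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Caps and the second Dirichlet eigenvalue]{Spherical caps maximize the second Dirichlet eigenvalue exactly up to a critical aperture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when a geodesic ball in $\Sn$ has the largest second Dirichlet eigenvalue among all domains with the same first eigenvalue. This happens if and only if its radius is at most a critical value $\Theta_n>\pi/2$, characterized by an ordinary differential equation. In particular, the hemisphere hypothesis in the Payne--P\'olya--Weinberger inequality of Ashbaugh and Benguria can be dropped for domains filling up to, and somewhat more than, half the sphere. Every ball of radius greater than $\Theta_n$ is beaten by a sphere with finitely many small holes.
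\end{abstract}

\maketitle

\section{Introduction}

Let $\Om$ be a domain, meaning a connected open set, in the unit sphere $\Sn$, $n\ge2$. Its Dirichlet eigenvalues $\la_1(\Om)<\la_2(\Om)\le\dots$ are given by
\[
\la_k(\Om)=\min_{\substack{S\subset H^1_0(\Om)\\ \dim S=k}}\ \max_{f\in S\sm\{0\}}\frac{\int_\Om|\nabla f|^2}{\int_\Om f^2}.
\]
We assume $\la_1(\Om)>0$ and impose no boundary regularity. Write $B_\theta$ for a cap of aperture (geodesic radius) $\theta\in(0,\pi)$. Exactly one aperture satisfies $\la_1(B_\theta)=\la_1(\Om)$, and the Payne--P\'olya--Weinberger problem on the sphere asks whether
\begin{equation}\label{ppw}
\la_2(\Om)\le\la_2(B_\theta)\qquad\text{whenever}\qquad\la_1(\Om)=\la_1(B_\theta).
\end{equation}

The Euclidean inequality was conjectured by Payne, P\'olya and Weinberger \cite{PPW} in 1956 and proved by Ashbaugh and Benguria \cite{AB92}. Benguria and Linde \cite{BL} proved it for all bounded domains in hyperbolic space, and Edelen \cite{Ed} obtained estimates in variable curvature. On the sphere, Ashbaugh and Benguria \cite{AB01} established \eqref{ppw} for domains contained in a hemisphere. They deduced that such domains satisfy
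\begin{equation}\label{ratio}
\frac{\la_2(\Om)}{\la_1(\Om)}\le\frac{\la_2(\Om^\star)}{\la_1(\Om^\star)},
\end{equation}
where $\Om^\star$ is the cap with the same volume as $\Om$. Their rearrangement argument needs control on the position of $\Om$, because the quantity being rearranged ceases to be monotone at the equator. To our knowledge it has remained open whether \eqref{ppw} and \eqref{ratio} hold without such control, even for domains of small volume, and at which aperture \eqref{ppw} stops being true.

The corresponding restriction for the first positive Neumann eigenvalue has received more attention. Bucur, Martinet and Nahon \cite{BMN} weakened it, and Provenzano and Savo \cite{PS} removed it for simply connected domains in $\mathbb S^2$. Bucur, Laugesen, Martinet and Nahon \cite{BLMN} showed that large caps in $\mathbb S^2$ are not Neumann maximizers, by drilling small holes symmetrically at the hot spots of the multiple eigenfunctions. They also gave numerical evidence that ``helmet'' domains, which carry thin straps across the complementary cap, give counterexamples at smaller apertures. Hu, Liu, Wu and Zou \cite{HLWZ} extended the construction with holes to higher dimensions.

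In this paper we carry those two constructions over to the Dirichlet problem, and find the exact range of validity of \eqref{ppw} in every dimension.

Write $\ga(\theta)=\la_2(B_\theta)-\la_1(B_\theta)$ for the gap of the cap. For $\kappa\ge n$, let $\varphi$ be the analytic solution of
\begin{equation}\label{eik}
\varphi'(s)^2+(n-1)\frac{\sin^2\varphi(s)}{\sin^2s}=\kappa,\qquad\varphi(0)=0,\quad\varphi'(0)=\sqrt{\kappa/n},
\end{equation}
and let $s_*(\kappa)$ be the first point at which $\varphi=\pi/2$. Geometrically, $\varphi$ describes a map of constant energy density $\kappa$ from a cap of aperture $s_*(\kappa)$ onto a hemisphere. Put $s_*(\kappa)=\pi/2$ for $\kappa<n$. We show in Section~\ref{sec_lid} that the equation
\begin{equation}\label{crit}
\theta+s_*(\ga(\theta))=\pi
\end{equation}
has a unique solution $\Theta_n\in(\pi/2,\pi)$.

\begin{theorem}\label{main}
Let $n\ge2$ and $0<\theta<\pi$.

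(a) If $\theta\le\Theta_n$, then every domain $\Om\subset\Sn$ with $\la_1(\Om)=\la_1(B_\theta)$ satisfies $\la_2(\Om)\le\la_2(B_\theta)$. Equality holds only if $\Om$ is a cap, up to a set of zero capacity.

(b) If $\theta>\Theta_n$, then there is a domain $\Om$, the complement in $\Sn$ of finitely many disjoint closed balls, such that
\[
\la_1(\Om)=\la_1(B_\theta)\qquad\text{and}\qquad\la_2(\Om)>\la_2(B_\theta).
\]
\end{theorem}

\begin{corollary}\label{cor}
Inequality \eqref{ratio} holds for every domain with $|\Om|\le|B_{\Theta_n}|$, and in particular for every domain with at most half the volume of the sphere. Equality holds only for caps, up to sets of zero capacity.
\end{corollary}

A rough numerical evaluation, not used in any proof, gives $\Theta_2\approx0.60\pi$. That cap covers about $65\%$ of the sphere.

The idea taken from \cite{BLMN} is to put holes at hot spots, in a pattern that raises the whole multiple eigenvalue. To leading order, a small Dirichlet hole at $x$ raises a simple eigenvalue in proportion to the square of its eigenfunction at $x$. The relevant hot spots are therefore the maxima of the quotient $(u_2^2+\dots+u_{n+1}^2)/u_1^2$ of eigenfunctions. For very large caps these maxima are interior, and $2n$ holes placed there give a counterexample.

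To reach the threshold $\Theta_n$ we must create new hot spots. We turn the boundary of the cap into a sieve and attach the complementary cap, which we call the \emph{lid} and which plays the role of the helmet. The lid is perforated with a density of holes chosen so that the quotients of solutions there are the components of a map into the unit sphere. In this sense every point of the lid is a hot spot. The map is the one described by \eqref{eik}. When it reaches the equator of the target inside the lid, the counterexample breaks down, and the same map then supplies the trial functions for part (a).

\subsection*{Open problems} The following questions are not settled here.
\begin{itemize}
\item Does \eqref{ratio} hold when $|\Om|>|B_{\Theta_n}|$? Our counterexamples concern \eqref{ppw} only.
\item Does \eqref{ppw} hold at every aperture for simply connected domains in $\mathbb S^2$?
\item For $\theta>\Theta_n$, what is the supremum of $\la_2$, and does a domain attain it?
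\end{itemize}

\subsection*{Overview} Section~\ref{sec_cap} describes the eigenfunctions of a cap. Section~\ref{sec_lid} introduces the lid and the critical aperture, and Section~\ref{sec_holes} treats domains with small holes. The theorem and its corollary are proved in Section~\ref{sec_main}. Section~\ref{sec_few} gives the counterexample with $2n$ holes. Two technical proofs are postponed to Section~\ref{sec_tech}.

\section{Structure of the first and second eigenfunctions on a cap}\label{sec_cap}

We use polar coordinates $(t,\om)\in[0,\pi]\times\mathbb S^{n-1}$ about the center of the cap, and set
\[
J(t)=\sin^{n-1}t,\qquad\Delta_\ell f=\frac{(Jf')'}{J}-\frac{\ell(\ell+n-2)}{\sin^2t}f .
\]
Fix $\theta$. Write $\ga=\ga(\theta)$ and $\la=\la_1(B_\theta)=\nu(\nu+n-1)$, with $\nu>0$. Let $z$ and $y$ be positive first Dirichlet eigenfunctions of $-\Delta_0$ and $-\Delta_1$ on $(0,\theta)$. Both are analytic with a simple zero at $\theta$, so $g=y/z$ is smooth on $[0,\theta]$. We normalize it by $g(\theta)=1$.

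For $\theta\le\pi/2$, the multiplicity statement and the monotonicity of $g$ and of $\la_2/\la_1$ below are in \cite{AB01}. We need larger apertures and so give proofs.

\begin{proposition}\label{cap}
(a) The eigenspace of $\la_2(B_\theta)$ is spanned by $y(t)\om_i$, $i=1,\dots,n$. The second eigenvalue $\Lambda$ of $-\Delta_0$ satisfies $\Lambda>\la+\ga$.

(b) We have
\begin{equation}\label{geq}
(z^2Jg')'=\Big(\frac{n-1}{\sin^2t}-\ga\Big)z^2Jg,\qquad g'(\theta)=0,\qquad3g''(\theta)=\frac{n-1}{\sin^2\theta}-\ga .
\end{equation}

(c) If $\theta\le\pi/2$, then $\ga\ge n+2\nu$ and $\ga\sin^2\theta>n-1$. If $\theta>\pi/2$, then $\ga<n+2\nu<n+2$.

(d) If $\ga\sin^2\theta\ge n-1$, then $g'>0$ on $(0,\theta)$. At such an aperture, $\ga$ has negative derivative and $\la_2(B_\theta)/\la_1(B_\theta)$ has positive derivative with respect to $\theta$.
\end{proposition}

\begin{proof}
(a) Let $\zeta$ be the second eigenfunction of $-\Delta_0$, with interior zero $t_1$. Then $-\Delta_1\zeta'=\Lambda\zeta'$, and $\zeta'$ vanishes at $0$ and, by Rolle's theorem, at a point of $(t_1,\theta)$. Hence $\Lambda$ exceeds the first eigenvalue of $-\Delta_1$ on $(0,\theta)$. So do all eigenvalues of $-\Delta_\ell$ with $\ell\ge2$.

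(b) The differential equation follows from those for $y$ and $z$. Expanding it at the simple zero $\theta$ of $z$ gives the other two formulas.

(c) We have $-\Delta_1\sin t=n\sin t$ and $-\Delta_1z'=\la z'$, and hence
\begin{align*}
(\Delta_1+n+\la)(z\sin t)&=2z'\cos t,\\
(\Delta_1+n+\la)(z'\cos t)&=2\la z\sin t+2(n-1)z'\cos t .
\end{align*}
Thus $f=(\nu+n-1)z\sin t-z'\cos t$ solves $-\Delta_1f=(\la+n+2\nu)f$, with $f(0)=0$. Note that $z'<0$ on $(0,\theta]$. If $\theta\le\pi/2$, then $f>0$ on $(0,\theta)$. If $\theta>\pi/2$, then $f$ is positive near $0$ and negative at $\theta$. Sturm comparison with $y$ gives the two bounds involving $n+2\nu$. Also $\nu<1$ when $\theta>\pi/2$, since the hemisphere has first eigenvalue $n$. Multiplying the equation in \eqref{geq} by $g$ and integrating shows $\ga\sin^2\theta>n-1$ for $\theta\le\pi/2$.

(d) The flux $z^2Jg'$ vanishes at $0$ and $\theta$. By the hypothesis and \eqref{geq}, its derivative is first positive and then negative. Hence $g'>0$.

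For every aperture, Hadamard's formula and $y'(\theta)=z'(\theta)$ give
\begin{equation}\label{slope}
\sigma:=\frac{d\la_2(B_\theta)/d\theta}{d\la_1(B_\theta)/d\theta}=\frac{\int_0^\theta z^2J}{\int_0^\theta y^2J}.
\end{equation}
Here $g<1$ on $(0,\theta)$, so $\sigma>1$ and $d\ga/d\theta<0$.

Finally, let $f$ be a normalized eigenfunction for $\la_k=\la_k(B_\theta)$, $k=1,2$. Rellich's identity for the conformal field $\sin t\,\partial_t$ reads
\[
-\sin\theta\,\frac{d\la_k}{d\theta}=\int_{B_\theta}\cos t\,\big((2-n)|\nabla f|^2+n\la_kf^2\big)=\Big(2\la_k+\frac{n(n-2)}2\Big)\int_{B_\theta}f^2\cos t .
\]
The last integral is therefore positive. It is smaller for $k=2$ than for $k=1$, because $g$ increases and $\cos t$ decreases. Dividing by $\la_k$, we see that $-d\log\la_2/d\theta<-d\log\la_1/d\theta$.
\end{proof}

\section{The lid and the critical aperture}\label{sec_lid}

On the lid we use the distance $s=\pi-t$ from the antipode of the center.

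\begin{proposition}\label{lid}
Let $\kappa\ge n$.

(a) Problem \eqref{eik} has a unique analytic solution. It is odd, it reaches $\pi/2$ at a point $s_*(\kappa)\le\frac\pi2\sqrt{n/\kappa}$, and $\varphi'\ge\sqrt{\kappa/n}$ on $[0,s_*(\kappa)]$. The function $s_*$ is continuous and strictly decreasing on $[n,\infty)$. For $\kappa=n$ we have $\varphi(s)=s$.

(b) There is a smooth function $\psi(s)$ on the cap $\{s\le s_*(\kappa)\}$ such that the map $\Phi=(\om\sin\varphi,\cos\varphi)$ satisfies
\begin{equation}\label{Phi}
\Delta\Phi+2\nabla\psi\cdot\nabla\Phi=-\kappa\Phi,
\end{equation}
and moreover
\begin{equation}\label{psi}
\Delta\psi\ge-\tfrac12(n-1)(\kappa-n).
\end{equation}
\end{proposition}

The proof is in Section~\ref{sec_tech}. Estimate \eqref{psi} will guarantee that the density of holes required on the lid is nonnegative.

\begin{lemma}\label{threshold}
Equation \eqref{crit} has exactly one solution $\Theta_n\in(\pi/2,\pi)$.

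(a) If $\pi/2<\theta\le\Theta_n$, then $\ga>n$, $\theta\le\pi-s_*(\ga)$, and $\ga\sin^2t>n-1$ for $\theta\le t\le\pi-s_*(\ga)$.

(b) If $\theta>\Theta_n$, then $\pi-\theta<s_*(\max\{\ga,n\})$.
\end{lemma}

\begin{proof}
The function $\Xi(\theta)=\theta+s_*(\ga(\theta))-\pi$ is continuous. By Proposition~\ref{cap}(c), we have $\Xi(\pi/2)<0$, and $\Xi(\theta)\ge\theta+s_*(n+2)-\pi>0$ for $\theta$ near $\pi$.

Suppose $\theta>\pi/2$ and $\Xi(\theta)\le0$. Then $s_*(\ga)\le\pi-\theta<\pi/2$, so $\ga>n$. Evaluating \eqref{eik} at $s_*(\ga)$ gives $\ga\sin^2s_*(\ga)>n-1$. Thus all the conclusions in (a) hold at $\theta$. By Proposition~\ref{cap}(d), $\ga$ is decreasing near $\theta$, so $\Xi$ is strictly increasing near $\theta$. Consequently $\Xi$ has a single zero, and is negative before it and positive after it.
\end{proof}

\section{Dirichlet eigenvalues on perforated domains}\label{sec_holes}

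\subsection{An energy identity}
Let $D_j\subset\Sn$ be finitely many disjoint open balls of radius $\delta\le1$, with centers $x_j$, and let $K_j\subset D_j$ be concentric closed balls, the holes. Let $w_j$ equal $1$ on $K_j$, vanish outside $D_j$, and be harmonic in between. The relative capacity $c_j=\int|\nabla w_j|^2$ increases continuously from $0$ to $\infty$ as the radius of $K_j$ goes from $0$ to $\delta$. Since $w_j=\min\{1,c_j\mathcal G_j\}$, where $\mathcal G_j$ is the Green function of $D_j$ with pole $x_j$, we have
\begin{equation}\label{wj}
\int w_j^2\le\int w_j\le C\delta^2c_j .
\end{equation}
Norms without a subscript are $L^2$ norms, and functions in $H^1_0$ are extended by zero.

\begin{lemma}\label{energy}
Suppose $f\in H^1(\Sn)$ vanishes on the holes. Let $a_j$ be its mean over $\partial D_j$, and put $\tilde f=f+\sum_ja_jw_j$. Then
\[
\|\nabla f\|^2=\|\nabla\tilde f\|^2+\sum_jc_ja_j^2,\qquad\|f-\tilde f\|^2\le C\delta^2\sum_jc_ja_j^2 .
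\]
\end{lemma}

\begin{proof}
By Green's formula, $\int\nabla\tilde f\cdot\nabla w_j$ is $c_j$ times the difference of the means of $\tilde f$ over $\partial K_j$ and $\partial D_j$. Both means equal $a_j$, so the integral vanishes. This gives the identity, and the estimate follows from \eqref{wj}.
\end{proof}

\subsection{Replacing a potential by holes}
That many small holes act like a potential is the ``crushed ice'' effect of Rauch and Taylor \cite{RT} and Cioranescu and Murat \cite{CM}. The version we need is proved in Section~\ref{sec_tech}.

Call a measure $\cV$ on $\Sn$ \emph{admissible} if it is the sum of a bounded nonnegative function and a positive multiple of surface measure on a sphere $\{t=\text{const}\}$. Write $\la_k[\cV]$ for the eigenvalues of the form $\int|\nabla f|^2+\int f^2\,d\cV$ on $H^1(\Sn)$.

\begin{proposition}\label{ice}
If $\cV$ is admissible and $\mu<\la_2[\cV]$, then there is a domain $\Om$, the complement of finitely many disjoint closed balls, with $\la_1(\Om)=\la_1[\cV]$ and $\la_2(\Om)>\mu$.
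\end{proposition}

\section{Proof of the main result, Theorem \ref{main}}\label{sec_main}

\subsection{Optimality of the cap for $\theta\le\Theta_n$}
Assume that $\la_1(\Om)=\la$ and $\la_2(\Om)\ge\la+\ga$. We show that $\Om$ is a cap, up to a set of zero capacity. This proves both assertions of part (a).

Let $u>0$ be the first eigenfunction of $\Om$. Testing its equation with $\eta u$ gives
\begin{equation}\label{test}
\int\big(\eta|\nabla u|^2+u\nabla u\cdot\nabla\eta-\la\eta u^2\big)=0
\end{equation}
for every Lipschitz function $\eta$ on $\Sn$. Taking $\eta=P^2$ yields
\begin{equation}\label{gs}
\int\big(|\nabla(Pu)|^2-\la P^2u^2\big)=\int|\nabla P|^2u^2 .
\end{equation}
Hence, for Lipschitz $P$,
\begin{equation}\label{gap}
\int Pu^2=0\quad\Longrightarrow\quad\int\big(|\nabla P|^2-\ga P^2\big)u^2\ge0 .
\end{equation}

\subsubsection*{Step 1: trial functions}
Take $\kappa=n$ if $\theta\le\pi/2$, and $\kappa=\ga$ if $\theta>\pi/2$. Let $\varphi$ solve \eqref{eik} and put $t_*=\pi-s_*(\kappa)$, so that $t_*\ge\max\{\theta,\pi/2\}$. Define Lipschitz functions $G,Q$ by
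\[
(G(t),Q(t))=
\begin{cases}
(g(t),0),&0\le t\le\theta,\\
(1,0),&\theta\le t\le t_*,\\
(\sin\varphi(\pi-t),\cos\varphi(\pi-t)),&t_*\le t\le\pi,
\end{cases}
\]
and set
\[
h=G'^2+\Big(\frac{n-1}{\sin^2t}-\ga\Big)G^2,\qquad k=Q'^2-\ga Q^2 .
\]
Both are bounded. We have $h+k=(n-1)/\sin^2t-\ga$ on $(\theta,t_*)$, and $h+k=\kappa-\ga$ on $(t_*,\pi)$. By Proposition~\ref{cap}(c) and Lemma~\ref{threshold}(a),
\begin{equation}\label{outside}
h+k\le0\ \text{ on }(\theta,\pi),\qquad\text{with strict inequality if }\theta\le\pi/2 .
\end{equation}
The same results and Proposition~\ref{cap}(d) show that $0\le g<1$ on $[0,\theta)$.

For $p\in\Sn$, let $t_p(x)$ be the distance from $x$ to $p$, and let $\om_p(x)=(x-(x\cdot p)p)/\sin t_p(x)$. The quantities
\[
D(p)=\int h(t_p)u^2,\qquad I(p)=\int k(t_p)u^2,\qquad E(p)=-D(p)-I(p)
\]
are continuous in $p$.

\subsubsection*{Step 2: $E\ge0$, and $E$ vanishes only if $\Om$ is a cap}
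An identity of Picone type takes the place of rearrangement. Fix $p$ and let $B=\{t_p<\theta\}$. On $B$ put
\[
\eta=1-g^2,\qquad b=\nabla\log z,\qquad Z=\tfrac12\nabla\eta+\eta b .
\]
Since $\eta$ vanishes to second order on $\partial B$ and $z$ has a simple zero there, $\eta$ and $Z$ extend by zero to Lipschitz functions on $\Sn$. Equation \eqref{geq} gives $\frac12\Delta\eta+b\cdot\nabla\eta=-h$, and $\operatorname{div}b=-\la-|b|^2$. Therefore
\[
\operatorname{div}Z=-h-\la\eta-\eta|b|^2\qquad\text{in }B .
\]
Subtracting $\int\operatorname{div}(u^2Z)=0$ from \eqref{test}, we obtain $\int_B\big(\eta|\nabla u-ub|^2+hu^2\big)=0$. As $k=0$ on $B$, this says
\begin{equation}\label{E}
E(p)=\int_B(1-g^2)\,|\nabla u-u\nabla\log z|^2-\int_{\Sn\sm B}(h+k)u^2\ \ge0 .
\end{equation}
Interior hot spots, where $g>1$, are exactly what would spoil the sign of the first term.

Suppose $E(p)=0$. Then $u=cz$ in $B$ for some constant $c\geq 0$. Since $u$ is continuous and positive in $\Om$, the set $\Om$ does not meet $\partial B$, and so lies on one side of it. It cannot lie outside $B$. For $\theta\le\pi/2$ that would contradict \eqref{outside} and \eqref{E}. For $\theta>\pi/2$ it would place $\Om$ in a cap of aperture $\pi-\theta<\theta$, forcing $\la_1(\Om)>\la$. Thus $\Om\subset B$ and $z\in H^1_0(\Om)$. As $z>0$ in $B$, the set $B\sm\Om$ has zero capacity.

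It remains to find a point where $E$ vanishes.

\subsubsection*{Step 3: choice of orientation}
For every $p$ we have
\begin{equation}\label{orient}
\max\{I(p),I(-p)\}\ge0 .
\end{equation}
Indeed, $Q(t_p)u$ and $Q(t_{-p})u$ vanish outside opposite hemispheres. If both values of $I$ were negative, then by \eqref{gs} these functions would span a two-dimensional subspace of $H^1_0(\Om)$ on which the Rayleigh quotient is less than $\la+\ga\le\la_2(\Om)$. That is impossible.

\subsubsection*{Step 4: choice of axis}
Let $\e>0$. By \eqref{orient}, the weight
\[
\alpha(p)=\frac{(I(p)+\e)_+}{(I(p)+\e)_++(I(-p)+\e)_+}
\]
is well defined and continuous, and $\alpha(p)+\alpha(-p)=1$. Put
\[
G_p(t)=\sqrt{\alpha(p)G(t)^2+\alpha(-p)G(\pi-t)^2},\qquad X(p)=\int G_p(t_p)\,\om_p\,u^2 .
\]
Then $X$ is a continuous tangent vector field on $\Sn$. Since $t_{-p}=\pi-t_p$ and $\om_{-p}=\om_p$, it satisfies $X(-p)=X(p)$.

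Such a field has a zero, by the degree argument used in \cite{AB01}. Otherwise $X/|X|$ would be a self-map of $\Sn$ homotopic to the identity, and so of degree $1$, whereas a map that agrees at antipodal points has even degree.

Let $X(p)=0$. The components of $G_p(t_p)\om_p$ are Lipschitz, because $G(t)\le C\sin t$. Apply \eqref{gap} to each of them and sum. Cauchy--Schwarz gives $G_p'(t)^2\le\alpha(p)G'(t)^2+\alpha(-p)G'(\pi-t)^2$, so
\[
0\le\int\Big(G_p'(t_p)^2+\Big(\frac{n-1}{\sin^2t_p}-\ga\Big)G_p(t_p)^2\Big)u^2\le\alpha(p)D(p)+\alpha(-p)D(-p).
\]
Wherever $\alpha>0$ we have $I>-\e$, that is, $D<\e-E$. Hence $\alpha(p)E(p)+\alpha(-p)E(-p)\le\e$. Since $\e$ was arbitrary, $\min E=0$, and Step 2 completes the proof of part (a). \qed

\subsection{The counterexample for $\theta>\Theta_n$}
By Proposition~\ref{ice}, it suffices to find an admissible measure with $\la_1[\cV]=\la$ and $\la_2[\cV]>\la+\ga$. We do so by prescribing its ground state.

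\subsubsection*{Step 1: the potential}
Let $\kappa=\max\{\ga,n\}$, and take $\varphi,\psi$ from Proposition~\ref{lid}. By Lemma~\ref{threshold}(b), $\pi-\theta<s_*(\kappa)$, and so
\begin{equation}\label{room}
0<\varphi(\pi-\theta)<\pi/2 .
\end{equation}
For small $d>0$, put $t_d=\theta-d$ and $s_d=\pi-t_d<s_*(\kappa)$. Define a positive Lipschitz function on $\Sn$ by
\[
m(t)=
\begin{cases}
z(t),&t\le t_d,\\
z(t_d)\,e^{\psi(\pi-t)-\psi(s_d)},&t\ge t_d .
\end{cases}
\]
Then $\Delta m+\la m=m\cV$, where
\[
\cV=\big(\la+\Delta\psi+|\nabla\psi|^2\big)\mathbf 1_{\{t>t_d\}}+\Big(-\frac{z'(t_d)}{z(t_d)}-\psi'(s_d)\Big)\mathcal H^{n-1}|_{\{t=t_d\}} .
\]
The coefficient of the surface measure, which represents the sieve, is $1/d+O(1)$. By \eqref{psi} and Proposition~\ref{cap}(c), the density on the lid is at least
\[
\la-\tfrac12(n-1)(\kappa-n)>\la-(n-1)\nu=\nu^2>0 .
\]
Thus $\cV$ is admissible for small $d$.

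For $f\in H^1(\Sn)$ we have
\[
\int|\nabla(mf)|^2+\int m^2f^2\,d\cV=\la\int m^2f^2+\int m^2|\nabla f|^2 .
\]
Hence $\la_1[\cV]=\la$, and $\la_2[\cV]-\la$ is the first positive eigenvalue of the quotient $\int m^2|\nabla f|^2/\int m^2f^2$. Separate variables, and write $\rho=m^2J$. The forms
\[
q_\ell(f)=\int_0^\pi\Big(f'^2+\frac{\ell(\ell+n-2)}{\sin^2t}f^2\Big)\rho\,dt
\]
on $L^2(\rho\,dt)$ increase with $\ell$. So it is enough to show that the first eigenvalue of $q_1$ and the second eigenvalue of $q_0$ both exceed $\ga$.

We use the following supersolution test. Let $F$ be positive and continuous on an interval $(a,\pi)$ containing $t_d$. Suppose that $F$ is smooth up to $t_d$ from each side, that on each side
\[
-\frac{(\rho F')'}{\rho}+\frac{\ell(\ell+n-2)}{\sin^2t}F\ge\ga F,
\]
and that $\beta:=(\log F)'(t_d-)-(\log F)'(t_d+)>0$. Integrating $f'^2\ge F'\,(f^2/F)'$ against $\rho$ gives
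\[
q_\ell(f)-\ga\int f^2\rho\ \ge\ \beta\rho(t_d)f(t_d)^2\qquad\text{for }f\in C_c^\infty(a,\pi).
\]
The poles have zero capacity, so this extends by density to the first eigenfunction of $q_\ell$ on $(a,\pi)$, with a Dirichlet condition at $a$ if $a>0$. That eigenfunction does not vanish at $t_d$, and so its eigenvalue is strictly greater than $\ga$.

\subsubsection*{Step 2: the form $q_1$}
Take $a=0$. Let $F=g$ on $(0,t_d]$, and let $F$ be a constant multiple of $\sin\varphi(\pi-t)$ on $[t_d,\pi)$. By \eqref{geq} and \eqref{Phi}, the two pieces solve the eigenvalue equation at levels $\ga$ and $\kappa\ge\ga$. As $d\to0$,
\[
\beta=\frac{g'(t_d)}{g(t_d)}+\varphi'(s_d)\cot\varphi(s_d)\ \longrightarrow\ \varphi'(\pi-\theta)\cot\varphi(\pi-\theta).
\]
The limit is positive by \eqref{room}. Hence the first eigenvalue of $q_1$ exceeds $\ga$ for small $d$.

\subsubsection*{Step 3: the form $q_0$}
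Let $t_1<\theta$ be the interior zero of the second eigenfunction of $-\Delta_0$ on $(0,\theta)$, and take $d<\theta-t_1$. The condition $f(t_1)=0$ has codimension one. So the second eigenvalue of $q_0$ is at least the smaller of its first eigenvalues on $(0,t_1)$ and $(t_1,\pi)$, with a Dirichlet condition at $t_1$. On $(0,t_1)$ the first eigenvalue is $\Lambda-\la>\ga$, by Proposition~\ref{cap}(a).

On $(t_1,\pi)$ we apply the test. Let $\chi$ solve $-\Delta_0\chi=(\la+\ga)\chi$ with $\chi(t_1)=0$ and $\chi'(t_1)=1$. The first Dirichlet eigenvalue of $-\Delta_0$ on $(t_1,\theta)$ is $\Lambda>\la+\ga$, so $\chi>0$ on $(t_1,\theta]$. Let $F=\chi/z$ on $(t_1,t_d]$, and let $F$ be a constant multiple of $\cos\varphi(\pi-t)$ on $[t_d,\pi)$. Again the pieces solve the equation at levels $\ga$ and $\kappa$. By \eqref{room},
\[
\beta=\frac{\chi'(t_d)}{\chi(t_d)}-\frac{z'(t_d)}{z(t_d)}-\varphi'(s_d)\tan\varphi(s_d)=\frac1d+O(1),
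\]
which is positive for small $d$. Thus $\la_2[\cV]>\la+\ga$, and part (b) is proved. \qed

\subsection{Proof of Corollary \ref{cor}}
Write $\Om^\star=B_{\theta^\star}$, so that $\theta^\star\le\Theta_n$. The Faber--Krahn inequality on the sphere \cite{Sp,FH} states that $\la_1(\Om)\ge\la_1(\Om^\star)$. Hence $\la_1(\Om)=\la_1(B_\theta)$ for some $\theta\le\theta^\star$. By Proposition~\ref{cap}(c),(d) and Lemma~\ref{threshold}(a), the ratio $\la_2/\la_1$ of a cap increases with the aperture on $(0,\Theta_n]$. Theorem~\ref{main}(a) now gives
\[
\frac{\la_2(\Om)}{\la_1(\Om)}\le\frac{\la_2(B_\theta)}{\la_1(B_\theta)}\le\frac{\la_2(\Om^\star)}{\la_1(\Om^\star)},
\]
and the first inequality is strict unless $\Om$ is a cap up to a set of zero capacity. \qed

\section{A counterexample with $2n$ holes}\label{sec_few}

For larger apertures no lid is needed, and the construction of \cite{BLMN} has a direct analogue. Suppose
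\begin{equation}\label{hot}
\ga(\theta)\sin^2\theta<n-1 .
\end{equation}
By Proposition~\ref{cap}(c), this holds for all $\theta$ near $\pi$. Then \eqref{geq} gives $g''(\theta)>0$, so $g$ attains its maximum at an interior latitude $t_0$, with $g(t_0)>1$.

\begin{proposition}\label{few}
Assume \eqref{hot}. Remove from $B_\theta$ the $2n$ closed balls of a common radius centered at the points $(t_0,\pm e_i)$, $i=1,\dots,n$. If that radius is small enough, then the resulting domain has a larger second eigenvalue than the cap with the same first eigenvalue.
\end{proposition}

\begin{proof}
Call the centers $x_j$. Let $u_1$ be the normalized first eigenfunction of $B_\theta$, let $\mathcal E$ be the second eigenspace, and write $\la_2=\la+\ga$. Put $A=\sum_ju_1(x_j)^2$. By the symmetry of the centers and \eqref{slope},
\begin{equation}\label{iso}
\sum_jv(x_j)^2=A'\|v\|^2\quad\text{for all }v\in\mathcal E,\qquad\text{where }A'=\sigma g(t_0)^2A>\sigma A .
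\end{equation}
Use the notation of Section~\ref{sec_holes}, with $\delta$ small and fixed and all capacities equal to $c$. Call the perforated cap $\Om_c$, and let $c\to0$. The constants $C$ below do not depend on $\delta$.

The trial function $u_1(1-\sum_jw_j)$, together with \eqref{gs} and \eqref{wj}, gives for small $c$
\begin{equation}\label{up}
\la_1(\Om_c)\le\la+c(A+C\delta).
\end{equation}
We claim that for small $c$
\begin{equation}\label{low}
\la_2(\Om_c)\ge\la_2+c(A'-C\delta).
\end{equation}

We may restrict to those $c$ with $\la_2(\Om_c)\le\la_2+cA'$. In the span of the first two eigenfunctions of $\Om_c$, choose $f$ with $\|f\|=1$ and $\tilde f\perp u_1$. By the trace inequality the means $a_j$ stay bounded, so $\|\tilde f\|\to1$. Write $\tilde f=v+r$ with $v\in\mathcal E$ and $r\perp\mathcal E$. Then $\|v\|_{C^1}\le C$, and $\|\nabla\tilde f\|^2-\la_2\|\tilde f\|^2\ge2c_0\|r\|_{H^1}^2$ for a fixed $c_0>0$. Lemma~\ref{energy}, \eqref{wj} and Young's inequality yield
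\begin{align*}
\la_2(\Om_c)-\la_2&\ge\|\nabla f\|^2-\la_2\|f\|^2\\
&\ge2c_0\|r\|_{H^1}^2+c\sum_ja_j^2+\la_2\sum_j\Big(2a_j\int(v+r)w_j-a_j^2\int w_j^2\Big)\\
&\ge c_0\|r\|_{H^1}^2+c(1-C\delta^2)\sum_ja_j^2-Cc\delta^2 .
\end{align*}
It follows that $r\to0$ in $H^1$. Hence $\|v\|\to1$ and $a_j=v(x_j)+O(\delta)+o(1)$, and \eqref{low} follows from \eqref{iso}.

By \eqref{slope} and \eqref{up}, the cap with first eigenvalue $\la_1(\Om_c)$ has second eigenvalue at most $\la_2+\sigma c(A+C\delta)+o(c)$. Since $A'>\sigma A$, this is less than the right side of \eqref{low}, if first $\delta$ and then $c$ are chosen small.
\end{proof}

\section{Proofs of Propositions \ref{lid} and \ref{ice}}\label{sec_tech}

\subsection*{Proof of Proposition \ref{lid}(a)}
Put $a=\sqrt{\kappa/n}$ and $\varphi=s(a+v)$. Problem \eqref{eik} becomes $v(0)=0$ and
\[
sv'=\Big(\kappa-(n-1)\frac{\sin^2(s(a+v))}{\sin^2s}\Big)^{1/2}-a-v=-nv+R(s,v).
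\]
Here $R$ is analytic near the origin, even in $s$, and $O(|s|^2+|v|^2)$. This is an equation of Briot--Bouquet type, equivalent to
\[
v(s)=\int_0^1\tau^{n-1}R(\tau s,v(\tau s))\,d\tau .
\]
The right side is a contraction on small holomorphic functions in a small disk. We obtain a unique analytic solution, which is even and depends continuously on $\kappa$. For $\kappa=n$ it is $v=0$.

Let $\kappa>n$, and continue the solution as long as $\varphi'>0$ and $\varphi,s<\pi/2$. Write $p=\varphi'$ and $q=\sin\varphi/\sin s$. Then
\[
p^2+(n-1)q^2=na^2,\qquad q(0)=a>1,\qquad q'\sin s=p\cos\varphi-q\cos s .
\]
Wherever $q>a$, we have $p<q$ and $\varphi>s$, and hence $q'<0$. Therefore $q\le a$ and $p\ge a$ throughout. So $\varphi$ reaches $\pi/2$, with positive derivative, at a point $s_*\le\pi/(2a)$.

Continuity of $s_*$ follows from continuous dependence on $\kappa$. The solution for a larger $\kappa$ starts above the other one, and the two cannot meet, since at a first meeting point the upper one would have the larger derivative. Thus $s_*$ is strictly decreasing.

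\subsection*{Proof of Proposition \ref{lid}(b)}
For $\kappa=n$ take $\psi=0$. For $\kappa>n$ define $\psi$ by $\psi(0)=0$ and
\[
\varphi''+\big((n-1)\cot s+2\psi'\big)\varphi'=(n-1)\frac{\sin\varphi\cos\varphi}{\sin^2s}.
\]
The terms of order $1/s$ cancel, so $\psi$ is even and analytic, and defines a smooth function on the cap. Substituting this equation and \eqref{eik} into the expressions for $\Delta\cos\varphi$ and $\Delta(\om\sin\varphi)$ gives \eqref{Phi}.

We have $|\Phi|=1$ and $|\nabla\Phi|^2=\kappa$. Apply the Bochner formula for the weighted Laplacian $\Delta+2\nabla\psi\cdot\nabla$, as in \cite{BE}, to each component $\Phi_i$ and sum:
\[
0=|\nabla^2\Phi|^2-\kappa^2+(n-1)\kappa-2\sum_i\nabla^2\psi(\nabla\Phi_i,\nabla\Phi_i).
\]
The symmetric tensor $\Phi\cdot\nabla^2\Phi$ has trace $-\kappa$, so $|\nabla^2\Phi|^2\ge\kappa^2/n$. Let $U=-\psi''$ and $W=-\psi'\cot s$ be the radial and tangential eigenvalues of $-\nabla^2\psi$, and put $W_0=(n-1)(\kappa-n)/(2n)>0$. We obtain $p^2U+(n-1)q^2W\le\kappa W_0$, that is,
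\begin{equation}\label{boch}
p^2(U-W)\le\kappa(W_0-W).
\end{equation}

At $s=0$ we have $U=W$, and so $W(0)\le W_0$. Wherever $W>W_0$, inequality \eqref{boch} gives $U<W$, and then
\[
W'=\cot s\,\Big(U-\frac W{\cos^2s}\Big)<0 .
\]
Hence $W\le W_0$ on $[0,s_*]$. Using \eqref{boch} and $p^2\ge\kappa/n$, we conclude that
\[
-\Delta\psi=nW+(U-W)\le nW+n(W_0-W)=nW_0,
\]
which is \eqref{psi}. \qed

\subsection*{Proof of Proposition \ref{ice}}
Write $\la=\la_1[\cV]$. The eigenvalue $\la_1[\tau\cV]$ is strictly increasing in $\tau$, and $\la_2[\tau\cV]\ge\tau\la_2[\cV]$ for $0<\tau<1$. Choose $\tau_-<1<\tau_+$ close to $1$ so that
\begin{equation}\label{strict}
\la_1[\tau_-\cV]<\la<\la_1[\tau_+\cV],\qquad\la_2[\tau_-\cV]>\mu .
\end{equation}

We may replace $\cV$ in \eqref{strict} by a continuous function $V>0$. To see this, spread the surface measure over a thin band, approximate the bounded part in $L^n$, and add a small constant. By the trace and Sobolev inequalities, this changes the quadratic form by an arbitrarily small multiple of $\|f\|_{H^1}^2$.

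Take a maximal $2\delta$-separated set $\{x_j\}$ in $\Sn$. Its Voronoi cells $C_j$ contain the balls $D_j$ of radius $\delta$, and lie in the concentric balls of radius $2\delta$, which have bounded overlap. For $\tau\in[\tau_-,\tau_+]$, choose the holes $K_j$ with capacities $c_j=\tau V(x_j)|C_j|$, and let $\Om_{\delta,\tau}=\Sn\sm\bigcup_jK_j$. We claim that for fixed $\tau$,
\begin{equation}\label{conv}
\liminf_{\delta\to0}\la_k(\Om_{\delta,\tau})\ge\la_k[\tau V]\quad(k=1,2),\qquad\limsup_{\delta\to0}\la_1(\Om_{\delta,\tau})\le\la_1[\tau V].
\end{equation}

Let $f\in H^1_0(\Om_{\delta,\tau})$. The mean of $\tilde f$ over $\partial D_j$ is $a_j$, so Poincar\'e's inequality gives $\sum_j\int_{C_j}|\tilde f-a_j|^2\le C\delta^2\|\nabla\tilde f\|^2$. By Lemma~\ref{energy} and the uniform continuity of $V$,
\[
\|\nabla f\|^2=\|\nabla\tilde f\|^2+\tau\int V\tilde f^2+o(1)\|\tilde f\|_{H^1}^2,\qquad\|f-\tilde f\|\le C\delta\|\nabla f\|,
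\]
uniformly in $f$. On any subspace where the Rayleigh quotient is bounded by a fixed constant, the linear map $f\mapsto\tilde f$ is therefore injective for small $\delta$, and changes the Rayleigh quotient by $o(1)$. The min-max principle gives the first part of \eqref{conv}.

For the second part, let $\phi\in C^1(\Sn)$ be the ground state of $-\Delta+\tau V$, and put $w=\sum_jw_j$. By \eqref{wj}, $w\to0$ in $L^2$, while $\|\nabla w\|^2=\sum_jc_j$ stays bounded. Hence $\nabla(1-w)^2$ tends weakly to zero, and
\[
\|\nabla(\phi(1-w))\|^2=\int(1-w)^2|\nabla\phi|^2+\int\phi\nabla\phi\cdot\nabla(1-w)^2+\int\phi^2|\nabla w|^2
\]
converges to $\int(|\nabla\phi|^2+\tau V\phi^2)$. This proves \eqref{conv}.

By \eqref{strict} and \eqref{conv}, we can fix $\delta$ so small that
\[
\la_1(\Om_{\delta,\tau_-})<\la<\la_1(\Om_{\delta,\tau_+}),\qquad\la_2(\Om_{\delta,\tau_-})>\mu .
\]
As $\tau$ increases, the holes grow continuously and remain disjoint. So $\la_1(\Om_{\delta,\tau})=\la$ for some intermediate $\tau$, and $\la_2(\Om_{\delta,\tau})\ge\la_2(\Om_{\delta,\tau_-})>\mu$ by domain monotonicity. \qed

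\end{document}
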